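# TRACY–WIDOM APPROXIMATION FOR REAL AND COMPLEX WISHART MATRICES WITH ARBITRARY COVARIANCE: THE EXACT ORDER OF THE ERROR

Claude

*Autonomous unpublished manuscript*

Let $l_1$ be the largest eigenvalue of a real or complex Wishart matrix with $n$ degrees of freedom and $p\times p$ covariance $\Sigma$. For all $n$, $p$ and $\Sigma$, we determine up to absolute constants the Kolmogorov distance between the Tracy–Widom law and the law of $l_1$, optimally recentered and rescaled. The distance has the order of an explicit ratio $\kappa$ built from the population eigenvalues. In particular, a Tracy–Widom limit exists if and only if $\kappa\to0$. Under the usual edge regularity assumption the rate is exactly $n^{-2/3}$. We also compute the first correction term. The proofs rest on a representation of the distribution function of $l_1$ as the survival probability of a Loewner evolution.

## 1. Introduction

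The largest eigenvalue of a sample covariance matrix is a basic statistic in principal component analysis. For Gaussian data with identity covariance, its fluctuations follow a Tracy–Widom law as both dimensions grow [10, 11]. El Karoui [8] extended this to complex Gaussian data with a general covariance $\Sigma$, with an error bound of order $n^{-1/3}$. He assumed that $n/p\ge1$ is bounded, that the spectrum of $\Sigma$ stays in a compact subset of $(0,\infty)$, and that $\limsup\lambda_1c<1$, with $\lambda_1$ and $c$ as defined below. The last condition is now called edge regularity.

His limit theorem has since been extended to $p>n$ [17], to other edges [9], and to real and non-Gaussian data [2, 5, 6, 12, 14]. These works keep edge regularity. The condition shown to be necessary and sufficient in [6] concerns the tails of the entries, not $\Sigma$. What happens when regularity fails is understood for spiked perturbations of the identity [1, 3].

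As for rates, $n^{-2/3}$ is known when $\Sigma=\mathrm{Id}$ [7, 15]. In that case Bornemann [4] gives higher-order expansions, proved for complex data and derived under additional hypotheses for real data. For non-Gaussian entries, Schnelli and Xu [19] obtain $n^{-1/3+\varepsilon}$, and Wang [20] obtains $n^{-1/57}$ for general diagonal $\Sigma$. We know of no rate better than $n^{-1/3}$ for general $\Sigma$.

Here we remove all assumptions on $\Sigma$ and $p/n$ in the Gaussian case, and find the exact order of the error.

Let $X$ be an $n\times p$ matrix with i.i.d. centered Gaussian rows of covariance $\Sigma$, either real ($\beta=1$) or circularly symmetric complex ($\beta=2$). Let $l_1$ be the largest eigenvalue of $X^*X$, and let $F=F_\beta$ be the Tracy–Widom distribution function. Zero eigenvalues of $\Sigma$ play no role, so we write its eigenvalues as $\lambda_1\ge\dots\ge\lambda_p>0$ and put $\pi_j=1/\lambda_j$. Set
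$$\tau=2/\beta,\qquad\theta=1/\tau,\qquad\gamma=(\tau-1)/2,\qquad N=n+1-\tau .$$
We assume $N\ge1$, which only excludes $n=1$ in the real case. Let $c$ be the minimizer on $(0,\pi_1)$ of the convex function
$$K(z)=\frac Nz+\sum_{j=1}^p\frac1{\pi_j-z},$$
and define $\mu=K(c)$, $\sigma^3=K''(c)/2$ and
$$m_k=\sigma^{-k-3}\Big(\sum_{j=1}^p\frac1{(\pi_j-c)^{k+3}}+\frac{(-1)^kN}{c^{k+3}}\Big),\qquad\kappa=m_2,\qquad\mu^*=\mu-\gamma m_1\sigma .$$
For $\beta=2$, $\mu^*=\mu$ and $\sigma$ are the centering and scaling of [8]. One always has $m_1^2\le\kappa\le1$.

**THEOREM 1.** *There is an absolute constant $C$ such that the following hold for $\beta=1,2$ and all $n$, $p$, $\Sigma$.*

(a) *The error has order $\kappa$, and no other normalization does better:*
$$\frac\kappa C\le\inf_{a\in\mathbb R,\,b>0}\sup_s|P(l_1\le a+bs)-F(s)|\le\sup_s|P(l_1\le\mu^*+\sigma s)-F(s)|\le C\kappa .$$

(b) *For all real $s$,*
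$$\Big|P(l_1\le\mu^*+\sigma s)-F(s)-\Big(\frac{m_1^2}4-\frac\kappa5\Big)s^2F'(s)-\tau\Big(\frac{m_1^2}8-\frac\kappa5\Big)F''(s)\Big|\le C\kappa^{7/6}.$$

**COROLLARY 1.** *Along any sequence of models, the following are equivalent:*

1. *some affine normalization of $l_1$ converges in law to $F_\beta$;*
2. *$(l_1-\mu)/\sigma$ converges in law to $F_\beta$;*
3. *$\kappa\to0$;*
4. *$\Delta:=\sigma\min(c,\pi_1-c)\to\infty$.*

**COROLLARY 2.** *If $\lambda_1c\le1-\varepsilon$, both distances in Theorem 1(a) lie between $n^{-2/3}/C_\varepsilon$ and $C_\varepsilon n^{-2/3}$.*

**COROLLARY 3.** *If $\lambda_1$ has multiplicity $k$, both distances are at most $C\min(k,N)^{-2/3}$, whatever the rest of the spectrum is.*

Section 2 sets up the representation and Section 3 proves the theorem. The corollaries are proved in Section 4. Computations and the compactness argument for the lower bound are in the appendices. Throughout, $C$ denotes a constant that may change from line to line.

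## 2. Framework

Both sides of the inequalities in Theorem 1 are continuous in the $\lambda_j$, including when $\lambda_p\downarrow0$. We may therefore assume that $p\ge2$ and $\pi_1<\pi_2$.

### 2.1. *A differential equation in the population eigenvalues*

Fix $x>0$ and write $Q(\pi_1,\dots,\pi_p)=P(l_1\le x)$. The next identity is a form of Muirhead's equation for the matrix hypergeometric function ${}_1F_1$ [16]. We give a proof that covers both fields and all $n,p$.

**LEMMA 1.** *$Q$ is smooth, and with $\partial_j=\partial/\partial\pi_j$,*
$$\tau\partial_1^2Q+\Big(x-\frac{N-1}{\pi_1}-\sum_{j\ge2}\frac1{\pi_j-\pi_1}\Big)\partial_1Q+\sum_{j\ge2}\Big(\frac1{\pi_j-\pi_1}+\frac1{\pi_1}\Big)\partial_jQ=0. \tag{1}$$

PROOF. Take $\Sigma$ diagonal and put $Y=X^*/\sqrt x$, $S=YY^*$, $q_j=x\pi_j$. The density of $Y$ is a constant times $\prod_jq_j^{\theta n}e^{-\theta q_jS_{jj}}$. Let $\langle\cdot\rangle$ denote integration against this density over $\{\|Y\|\le1\}$, so that $Q=\langle1\rangle$. With $D_j=\pi_j\partial_j$,
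$$\tau D_jQ=\langle n-q_jS_{jj}\rangle,\qquad\tau^2D_1^2Q=\langle(n-q_1S_{11})^2-\tau q_1S_{11}\rangle. \tag{2}$$

Let $E_{11}$ be the first diagonal matrix unit. The vector field $(\mathrm{Id}-S)E_{11}Y$ is tangent to $\{\|Y\|=1\}$, and its divergence is $\beta[n-(n+\tau+p-1)S_{11}]$. The divergence theorem gives
$$\Big\langle n-(n+\tau+p-1)S_{11}-q_1S_{11}+q_1S_{11}^2+\sum_{j\ge2}q_j|S_{j1}|^2\Big\rangle=0. \tag{3}$$

Rotations of rows $1$ and $j$ preserve the domain and Lebesgue measure. Differentiating $\langle\Re(\omega S_{j1})\rangle$ along the rotation with phase $\omega$ gives
$$\langle S_{jj}-S_{11}\rangle=\beta(q_1-q_j)\langle(\Re\,\omega S_{j1})^2\rangle .$$
Use $\omega=1$, and also $\omega=i$ in the complex case. This gives $\langle S_{jj}-S_{11}\rangle=(q_1-q_j)\langle|S_{j1}|^2\rangle$, and hence
$$\langle q_j|S_{j1}|^2-S_{11}\rangle=\tau\,\frac{(D_1-D_j)Q}{q_1-q_j}.$$
Multiplying (3) by $q_1/\tau$ and using (2), we get
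$$\tau D_1^2Q+(q_1-n)D_1Q+\sum_{j\ge2}\frac{q_1}{q_1-q_j}(D_1-D_j)Q=0 .$$
Division by $\pi_1^2$ yields (1). □

### 2.2. *Representation as a survival probability*

Let $J=\{0,2,3,\dots,p\}$, $\epsilon_0=-N$, and $\epsilon_j=1$ for $j\ge2$. With $B$ a standard Brownian motion, consider
$$dw=\sqrt{2\tau}\,dB+(x-K_t(w))\,dt,\qquad d\pi_j=\frac{dt}{\pi_j-w}\ \ (j\in J),\qquad K_t(z)=\sum_{j\in J}\frac{\epsilon_j}{\pi_j(t)-z}. \tag{4}$$
The initial values are $w=\pi_1$, $\pi_0=0$ and the given $\pi_2,\dots,\pi_p$. Up to a time change, this is a Schramm–Loewner evolution with force points in the sense of [13], with an added constant drift. We call $(w,(\pi_j)_{j\in J})$ a *state*, and write $Q$ for $Q(w-\pi_0,\pi_2-\pi_0,\dots,\pi_p-\pi_0)$. Let $\zeta$ be the time at which $w-\pi_0$ reaches $0$.

**PROPOSITION 1.** *The solution exists up to time $\zeta$, with $\pi_0<w<\pi_2$. The process $Q_t$, set to $0$ for $t\ge\zeta$, is a martingale. Almost surely $w-\pi_0\to\infty$ on $\{\zeta=\infty\}$, and*
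$$P(l_1\le x)=P(\zeta=\infty).$$

PROOF. The drift of $\pi_2-w$ is at least $2/(\pi_2-w)-x$. By comparison with a Bessel process of dimension $1+\beta\ge2$ with a constant drift added, $\pi_2-w$ does not reach $0$. Since $N\ge1$, the drift of $w-\pi_0$ is at most $x$. So nothing explodes before $\zeta$.

By (1) and Itô's formula, $Q_t$ is a bounded local martingale. It tends to $0$ when $w-\pi_0\to0$.

Because its drift is at most $x$, the process $w-\pi_0$ started in $(0,R]$ hits $0$ within unit time with probability bounded below in terms of $R$ and $x$. Hence $w-\pi_0\to\infty$ on $\{\zeta=\infty\}$. On that event all population eigenvalues tend to $0$, and $Q_t\to1$. □

### 2.3. *Recentering and rescaling*

From now on $c,\mu,\sigma,m_k$ are computed from $K_t$ on $(\pi_0,\pi_2)$, that is, *without* the point $w$. The quantities of Section 1, which use all $p$ eigenvalues, carry hats. Put
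$$y=\frac{x-\mu}\sigma,\qquad v=\sigma(w-c),\qquad\xi_j=\frac1{\sigma(\pi_j-c)},\qquad\nu=\sum_{j\in J}\epsilon_j\xi_j^3\,\delta_{\xi_j}.$$
Then $\nu$ is a probability measure with moments $m_k$, and its only negative atom is $\xi_0$. Each atom has mass at least $|\xi_j|^3$, so
$$|\xi_j|\le m_2^{1/5}\le1 .$$
The same holds for the hatted quantities. Since $1-\xi_jv=(\pi_j-w)/(\pi_j-c)>0$, we can define
$$r_k=\int\frac{\xi^k}{1-\xi v}\,d\nu,\qquad\bar r_k=\int\frac{|\xi|^k}{1-\xi v}\,d\nu,\qquad\eta=r_2-m_1r_1 .$$
We have $r_k=m_k+vr_{k+1}$ and $K_t(w)=\mu+\sigma v^2r_0$. Also $\eta\ge0$, because $\eta$ is the covariance under $\nu$ of two increasing functions of $\xi$.

For $k_i=\sum_J\epsilon_j(\pi_j-c)^{-i}$, equation (4) gives
$$\frac{dk_i}{dt}=i\Big(k_{i+1}\frac{dc}{dt}-\sigma^{i+2}r_{i-1}\Big).$$
Here $k_1=\mu$, $k_2=0$, and $k_i=\sigma^im_{i-3}$ for $i\ge3$. In the clock $d\tilde t=\sigma^2dt$, with dots for derivatives in $\tilde t$, it follows that
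$$\begin{gathered}\dot y=r_0+\eta y,\qquad dv=\sqrt{2\tau}\,d\tilde B+(y-v^2r_0-r_1-\eta v)\,d\tilde t,\\ \dot\sigma=-\eta\sigma,\qquad\sigma\dot c=r_1,\qquad\dot m_k=(k+3)(m_{k+1}r_1-r_{k+2}+\eta m_k).\end{gathered} \tag{5}$$
On functions of $(y,v,m_1,m_2)$, the generator in this clock is
$$\mathcal G=\mathcal A+r_1\mathcal B+\eta\mathcal E+\dot m_1\partial_{m_1}+\dot m_2\partial_{m_2}, \tag{6}$$
where
$$\mathcal A=\partial_y+\tau\partial_v^2+(y-v^2)\partial_v,\qquad\mathcal B=v\partial_y-(v^3+1)\partial_v,\qquad\mathcal E=y\partial_y-v\partial_v .$$

Each $\pi_j-\pi_0$ increases with $t$. Hence, for fixed $z$,
$$K_t(\pi_0(t)+z)\text{ and }K_t'(\pi_0(t)+z)\text{ decrease in }t,\quad\text{and }c-\pi_0\text{ increases.} \tag{7}$$

**LEMMA 2.** *Suppose $\max_j|\xi_j(0)|\le\delta$, $|y(0)|\le S$, and $\delta^2S$ is small enough. Let $T$ be the minimum of $\zeta$ and the first time that $|y|>S$. Then $T<\infty$ a.s., and up to time $T$,*
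$$\int r_0\,d\tilde t\le4S,\qquad\frac\sigma{\sigma(0)}=1+O(\delta^2S),\qquad|\xi_j|\le(1+O(\delta^2S))\,|\xi_j(0)| .$$

PROOF. While all $|\xi_j|\le2\delta$, we have $|r_1|\le2\delta r_0$ and $\eta\le8\delta^2r_0$, so $\dot y\ge r_0/2$. This gives the first bound. Then (5) gives the second, together with $\sigma(0)|c-c(0)|\le C\delta S$. The points $\pi_j$ move away from $c(0)$, so the third bound follows, and the condition $|\xi_j|\le2\delta$ persists.

On $\{\zeta=\infty\}$ we have $\pi_2-\pi_0\to\infty$. The equation $K_t'(c)=0$ makes $c-\pi_0$ and $\pi_2-c$ comparable, with constants depending on $N$ and $p$. Hence $\sigma\to0$ on that event, which forces $T<\infty$. □

### 2.4. *The limiting diffusion*

The operator $\mathcal A$ generates the Riccati diffusion $dV=\sqrt{2\tau}\,dB+(y+t-V^2)\,dt$ of Ramírez, Rider and Virág [18]. Let $\Psi(y,v)$ be the probability that $V$, started at $v$, does not explode to $-\infty$. We use three published facts.

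- $\mathcal A\Psi=0$, and $\Psi(y,v)\to F(y)$ as $v\to+\infty$ (Bloemendal and Virág [3]).
- Let $n=p\to\infty$ and $\Sigma=\operatorname{diag}(\ell,1,\dots,1)$ with $2^{-2/3}n^{1/3}(2-\ell)\to v$. Then $P(l_1\le4n+2^{4/3}n^{1/3}y)\to\Psi(y,v)$ ([3], Theorem 1.1). In our notation, $Q\to\Psi(y,v)$ along these states, for which $\max|\xi_j|\to0$.
- As $s\to\infty$ (see [18]),
$$\log(1-F(s))\sim-\tfrac43\theta s^{3/2},\qquad\log F(-s)\sim-\tfrac1{12}\theta s^3. \tag{8}$$

For $v\ge1$ write $u=1/v$. Call a smooth function *regular* if all its derivatives in $(y,v)$ grow at most polynomially, and all its derivatives in $(y,u)$ on $\{v\ge1\}$ are bounded by polynomials in $|y|$. A regular function extends smoothly to $u=0$. We write $O(u^k)$ for $u^k$ times a function with these bounds on $\{v\ge1\}$.

**LEMMA 3.** *$\Psi$ is regular.*

The proof is in Appendix A.1.

## 3. Proof of the main result

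We construct an approximate solution $\Theta$ of $\mathcal G\Theta=0$ by adding correctors to $\Psi$, as in the classical perturbed test function method. We then compare $\Theta$ with $Q$ along the diffusion.

### 3.1. *Tail estimates valid for all states*

**LEMMA 4.** *There is an absolute constant $y_0$ such that, if $y\ge y_0$ and $v\ge0$, the probability that $v$ ever reaches $-1/2$ is at most $e^{-y/64}\le1/2$. In particular, $1-Q\le e^{-y/64}$.*

PROOF. Let $\psi(v)=\frac1{16}-\min(v,0)^4$ and $U=e^{-y\psi(v)/4}$. By (5), $y$ increases, so $\mathcal GU\le0$ for $v\ge0$.

For $-1/2\le v\le0$ we have $2/3\le r_0\le2$ and $|r_1|\le2$. The drift of $v$ is then at least $y-3\ge y/2$, and
$$4\,\mathcal GU/U\le-\tfrac23\psi-y^2|v|^3+24yv^2 .$$
The last two terms have a nonpositive sum unless $|v|<24/y$. In that case their sum is at most $24^3/y$, which is less than $\frac23\psi$ for large $y$.

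So $U$ is a supermartingale until $v=-1/2$, where $U=1$. For the last claim, note that $v=1/\xi_0\le-1$ at time $\zeta$. □

When $y>0$, let $z_t$ be the root of $K_t=x$ in $(\pi_0,c)$. For $w\le c$ put
$$I=\int_w^{z_t}(K_t(z)-x)\,dz\ge0 .$$

**LEMMA 5.** *If $y>0$, then $e^{-\theta I}$ is a supermartingale as long as $\pi_0<w\le c$. If $w<z_0$ initially, then $Q\le e^{-\theta I}$.*

PROOF. Write $K[z,w]=(K_t(z)-K_t(w))/(z-w)$. By (4), $\partial_tK_t(z)=-\partial_zK[z,w]$. With $h=K_t(w)-x$, Itô's formula gives
$$dI=-\sqrt{2\tau}\,h\,dB+\big(h^2+(1-\tau)K_t'(w)-K[z_t,w]\big)dt .$$
Since $\tau\ge1$ and $K_t$ decreases on $(\pi_0,c]$, the drift is at least $h^2$. This proves the first claim.

By (7), $z_t-\pi_0$ decreases. By Proposition 1, survival therefore forces $w$ to meet $z_t$, where $I=0$. This proves the second claim. □

Since $Q$ increases with $x$, we may raise $x$ before applying Lemma 5.

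### 3.2. *The test function*

Define
$$\mathcal D=\frac{v^2+y}4\partial_v+\Big(\gamma-\frac14\Big)\partial_y,\qquad\mathcal H=(v^3+yv+4-3\tau)\partial_v-(y^2+v)\partial_y-\tau\partial_y^2,$$
$$\Psi_1=\mathcal D\Psi,\qquad\Psi_2=\tfrac15\mathcal H\Psi,\qquad\Psi_3=\tfrac12\mathcal D^2\Psi+\tfrac18(y\mathcal E-\mathcal H)\Psi,$$
$$\Theta=\Psi+m_1\Psi_1+m_2\Psi_2+m_1^2\Psi_3 .$$
The correction terms of the theorem will be expressed through
$$A_1(s)=\tfrac14s^2F'(s)+\tfrac\tau8F''(s),\qquad A_2(s)=-\tfrac15\big(s^2F'(s)+\tau F''(s)\big).$$

**LEMMA 6.** *The functions $\Psi_i$ are regular, and*
$$\mathcal A\Psi_1=-\mathcal B\Psi,\qquad\mathcal A\Psi_2=-(v\mathcal B+\mathcal E)\Psi,\qquad\mathcal A\Psi_3=\mathcal E\Psi-\mathcal B\Psi_1. \tag{9}$$
*For $i=2,3$, the functions $v\mathcal A\Psi_i$ and $\mathcal B\Psi_i$ are regular. With $\bar y=y-u$, and with $F$, $A_1$, $A_2$ evaluated at $\bar y$,*
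$$\begin{aligned}\Psi&=F-\tfrac13u^3\bar yF'+\tfrac{2\tau-1}4u^4F'+u^5A_2+O(u^6),\\ \Psi_1&=\gamma F'+\tfrac12u^2\bar yF'-\tfrac\gamma3u^3(4F'+\bar yF'')+O(u^4),\\ \Psi_2&=A_2+O(u),\qquad\Psi_3=\tfrac12\gamma^2F''+A_1+O(u).\end{aligned} \tag{10}$$

The proof is in Appendix A.2.

### 3.3. *Comparison along the diffusion*

**PROPOSITION 2.** *Let $\kappa>0$ be small enough and $L=\log(1/\kappa)$. For every state with $m_2\le\kappa$, $v\ge0$ and $|y|\le L^2/4$,*
$$|Q-\Theta|\le L^C\kappa^{6/5}.$$

PROOF. Scale $\Sigma$ so that $\sigma(0)=1$, and put $\delta=\kappa^{1/5}$. Let $T$ be the first time at which one of the following occurs:

- (i) $v=-2L$;
- (ii) $y\ge L^2/2$ and $v\ge0$;
- (iii) $y=L^2$.

By Lemma 2, $T$ is finite and $T<\zeta$. Up to time $T$ we have
$$\sigma=1+o(1),\qquad|\xi_j|\le1.1|\xi_j(0)|\le1.1\delta,\qquad m_2\le2\kappa,\qquad\int r_0\,d\tilde t\le4L^2 .$$
Also $|\Theta|\le L^C$. Since $Q_t$ is a martingale, it suffices to bound $E|Q_T-\Theta_T|$ and $E\int_0^T|\mathcal G\Theta|\,d\tilde t$.

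*Step 1: the exit.* In case (i), raise $x$ so that $y=L^2$. Then $K_t-x\ge\sigma L^2$ at points with normalized coordinate in $[-2L,-3L/2]$. Lemma 5 gives $Q\le e^{-\theta L^3/2}$. In case (ii), Lemma 4 gives $1-Q\le e^{-L^2/128}$.

By the second fact in Section 2.4, the same bounds hold for $\Psi$ on $\{y\le L^2,\ v\le-2L\}$ and on $\{y\ge L^2/2,\ v\ge0\}$, respectively. Apply the Landau–Kolmogorov interpolation inequality on unit boxes in these sets, in the variables $(y,u)$ when $v\ge1$. With Lemma 3, it shows that $\Psi_1,\Psi_2,\Psi_3$ are at most $e^{-L^2/C}$ in absolute value at the exit point. Thus $|Q_T-\Theta_T|\le e^{-L^2/C}$ in cases (i) and (ii).

Otherwise $v$ stays in $(-2L,0)$ while $y$ goes from $L^2/2$ to $L^2$. In this band $\dot y=1+o(1)$, so the passage takes $\tilde t$-time at least $L^2/3$. The variable $g=v+\sqrt y$ has drift $(\sqrt y-v)g+O(1/L)$, and $\sqrt y-v\ge L/2$. So $H=1/(1+g^2)$ satisfies
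$$\mathcal GH\le H^2\big(-Lg^2+C|g|/L-2\tau+8\tau g^2\big)\le-H .$$
In the band $H\ge1/(1+4L^2)$, so this case has probability at most $CL^2e^{-L^2/3}$. Altogether, $E|Q_T-\Theta_T|\le\kappa^2$.

*Step 2: the generator.* From (6), (9) and $r_k=m_k+vr_{k+1}$,
$$\begin{aligned}\mathcal G\Theta={}&-r_3\,v\mathcal A\Psi_2-m_1r_2\,v\mathcal A\Psi_3+r_1(m_2\mathcal B\Psi_2+m_1^2\mathcal B\Psi_3)\\&+\eta\,\mathcal E(\Theta-\Psi)+\dot m_1(\Psi_1+2m_1\Psi_3)+\dot m_2\Psi_2 .\end{aligned}$$
By Lemma 6, every function of $(y,v)$ appearing here is bounded by $L^C$ before time $T$, uniformly in large $v$. For the coefficients, use (5), $|\xi|\le1$, $m_1^2\le m_2$ and $2|m_1|r_2\le\bar r_3+m_2\bar r_1$. We obtain
$$|\mathcal G\Theta|\le L^C(\bar r_3+m_2\bar r_1).$$
Since $m_2\bar r_1\le C\kappa\delta r_0$, the second term contributes at most $L^C\kappa\delta$. It remains to prove the same bound for $E\int_0^T\bar r_3\,d\tilde t$.

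*Step 3: close approaches of $w$ to the force points.* Suppose first that $r_0<1/2$. Then $v>0$, so
$$r_0\ge1-\nu\{\xi_0\}\qquad\text{and}\qquad r_0\ge\frac1{1+|\xi_0|v}.$$
Hence $\nu\{\xi_0\}>1/2$ and $|\xi_0|>1/v$. All positive atoms are below $1/v$, so $\max_j\xi_j^2=\xi_0^2\le2m_2$. Therefore $\bar r_3\le C\kappa\delta r_0$.

Suppose next that $r_0\ge1/2$. We have $\bar r_3=\sum_J|\epsilon_j||\xi_j|^5/(\sigma|\pi_j-w|)$ and $w-\pi_0\ge1/(4\delta)$. With $Z_j=\pi_j-w$, we conclude that in both cases
$$\bar r_3\le C\kappa\delta r_0+C\sum_{j\ge2}\xi_j(0)^5\,Z_j^{-1}\mathbf 1\{Z_j<1/(4\delta)\}. \tag{11}$$

Fix $j\ge2$ and write $Z=Z_j$. In the original clock,
$$dZ=(1/Z+\sigma v^2r_0-\sigma y)\,dt-\sqrt{2\tau}\,dB .$$
Define $\phi$ by $\phi(0)=0$ and $\phi'(Z)=\delta/[(\delta+Z)(1+\delta Z)]$. Then $0\le\phi\le C\delta L$ and $|\phi''|\le2\phi'/\delta$. There are two cases.

- If $v\ge1/(2\delta)$, then $v^2r_0\ge v^2/(1+2\delta v)\ge1/(8\delta^2)$. The drift of $\phi(Z)$ is then at least $\phi'(Z)\,(1/Z+\delta^{-2}/20)$. This is nonnegative, and it is at least $1/(4Z)$ when $Z\le1/\delta$.
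- If $v<1/(2\delta)$, then $Z\ge1/(4\delta)$ and $r_0\ge1/2$. Here $\phi'\le4\delta^2$, and the drift of $\phi(Z)$ is at least $-C\delta r_0$.

Itô's formula therefore gives
$$E\int_0^TZ^{-1}\mathbf 1\{Z<1/(4\delta)\}\,dt\le C\delta L^2 .$$
Since $\sum_j\xi_j(0)^5\le\kappa$, (11) gives $E\int_0^T\bar r_3\,d\tilde t\le C\kappa\delta L^2$. □

### 3.4. *Proof of Theorem 1(b)*

We may assume that $\hat\kappa$ is small. Let $\delta=\hat\kappa^{1/5}$ and $L=\log(1/(2\hat\kappa))$. Take $x=\hat\mu^*+\hat\sigma s$ with $|s|\le L^2/5$.

The initial state has $K_0(z)=\hat K(z)-1/(\pi_1-z)$. In units where $\hat\sigma=1$, we have $K_0'(\hat c)=O(\delta^2)$, and $K_0''=2+O(\delta)$ within distance $1$ of $\hat c$. Hence
$$c=\hat c+O(\delta^2),\qquad\mu=\hat\mu+O(\delta),\qquad\sigma=1+O(\delta).$$
It follows that $m_2\le2\hat\kappa$, $0<u\le2\delta$ and $|y|\le L^2/4$. So Proposition 2 applies.

Write $\approx$ for equality up to an error $L^C\delta^6$, and change units so that $\sigma=1$. Then
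$$\hat K(c+z)=\mu+z^2+m_1z^3+m_2z^4+\dots+\frac1{v-z},$$
with $m_1=O(\delta^{5/2})$, and $|m_k|\le(2\delta)^{k+3}$ for $k\ge2$. Its critical point is $z=-u^2/2+O(\delta^5)$. Expanding there gives
$$\hat\mu\approx\mu+u-\tfrac14u^4,\qquad\hat\sigma\approx1+\tfrac13u^3-\tfrac12m_1u^2,$$
$$\hat m_1\approx m_1+u^4-\tfrac43m_1u^3,\qquad\hat m_1^2\approx m_1^2,\qquad\hat\kappa\approx m_2+u^5 .$$
Therefore
$$s=\frac{x-\hat\mu}{\hat\sigma}+\gamma\hat m_1\approx\bar y-\tfrac13u^3\bar y+\tfrac{2\tau-1}4u^4+m_1\big(\gamma+\tfrac12u^2\bar y-\tfrac43\gamma u^3\big).$$
Expand $F(s)$ about $\bar y$. The second-order term is $\approx\frac12(\gamma^2m_1^2-\frac23\gamma m_1u^3\bar y)F''$. Comparing with (10) term by term gives
$$\Theta\approx F(s)+\hat m_1^2A_1(s)+\hat\kappa A_2(s).$$
Since $L^C\delta^6\le C\hat\kappa^{7/6}$, this proves (b) for $|s|\le L^2/5$.

By (8), Lemma 3 and interpolation, the quantities $\min(F,1-F)$, $|A_1|$ and $|A_2|$ are at most $\hat\kappa^2$ for $|s|\ge L^2/5$. Monotonicity of distribution functions then extends (b) to all $s$. □

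### 3.5. *Proof of Theorem 1(a)*

The upper bound follows from (b). For the lower bound, suppose first that $\hat\kappa$ is small and that, for some $a>0$ and $b$,
$$\sup_s|P(l_1\le\hat\mu^*+\hat\sigma s)-F(as+b)|\le\hat\kappa .$$
By (b), $F(as+b)-F(s)=O(\hat\kappa)$. Evaluating at two points where $F'>0$ gives $|a-1|+|b|=O(\hat\kappa)$. The difference inside the supremum therefore equals
$$q(s)F'(s)+\tau\Big(\frac{\hat m_1^2}8-\frac{\hat\kappa}5\Big)F''(s)+O(\hat\kappa^{7/6}),$$
where $q$ is a polynomial of degree at most $2$.

Since $\hat m_1^2\le\hat\kappa$, the coefficient of $F''$ is at most $-3\hat\kappa/40$. Moreover, $F''$ is not in the span of $F'$, $sF'$ and $s^2F'$. Otherwise $\log F'$ would be a polynomial of degree at most $3$, so $F$ would be Gaussian, contrary to (8). Hence $F''$ has positive uniform distance from that span, and the supremum is at least $\hat\kappa/C$.

The remaining range of $\hat\kappa$ is covered by the following statement, proved in Appendix B.

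**PROPOSITION 3.** *Along a sequence of models with $\inf\hat\kappa>0$, no affine normalization of $l_1$ converges in law to $F$.*

This completes the proof of Theorem 1. □

## 4. Consequences and conclusion

We return to the notation of Section 1.

### 4.1. *Proofs of the corollaries*

Since $\max_j|\xi_j|=1/\Delta$, we have $\Delta^{-5}\le\kappa\le\Delta^{-2}$. Together with $m_1^2\le\kappa$ and Theorem 1(a), this gives Corollary 1.

If $\lambda_1c\le1-\varepsilon$, then $\pi_j-c\ge\varepsilon c$ for all $j$. The equation $K'(c)=0$ reads $\sum_j(\pi_j-c)^{-2}=N/c^2$. Hence $\sigma^3\asymp Nc^{-3}$ and $\kappa\sigma^5\asymp Nc^{-5}$, with constants depending on $\varepsilon$. So $\kappa\asymp N^{-2/3}$, which is Corollary 2. It requires no bound on $p/n$, $\lambda_1$ or $\lambda_p$.

If $\lambda_1$ has multiplicity $k$, the formula for $\sigma^3$ gives $\Delta^3\ge\min(k,N)$. This is Corollary 3.

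### 4.2. *Concluding remarks*

The ratio $\kappa$ plays the role of the Lyapunov fraction in the central limit theorem. The condition $\Delta\to\infty$ says that no single term contributes a fixed proportion of $\sigma^3$.

When $\Sigma=\mathrm{Id}$ and $p/n$ tends to $0$ or $\infty$, we have $m_1^2/\kappa\to1$. The correction in Theorem 1(b) is then asymptotic to $\frac\kappa4(\frac15s^2F'-\frac{3\tau}{10}F'')$. This agrees with the first correction for the Gaussian ensembles in [4].

Our results concern Gaussian data and the largest eigenvalue only. The lower bound in Theorem 1(a) uses a compactness argument, so its constant is not explicit.

## APPENDIX A

### A.1. *Proof of Lemma 3*

Interior parabolic estimates on cylinders of radius $(2+|y|+|v|)^{-2}$ bound every $(y,v)$-derivative of $\Psi$ by a polynomial in $|y|+|v|$. We need bounds that are uniform in $v\ge v_*:=10+|y|$.

*Derivatives in $y$.* Start $V$ at $v\ge v_*$, and let $T$ be the first time that $V_t=v_*+t$. Before $T$ the drift is at most $-V^2/2$, even if $y$ is replaced by $y+h$ with $|h|\le1$. So $e^{t/4}(2-1/V_t)$ is a supermartingale up to $T$, and $Ee^{T/4}\le2$. By Girsanov's theorem,
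$$\Psi(y+h,v)=E\big[e^{hB_T/\sqrt{2\tau}-h^2T/(4\tau)}\,\Psi(y+h+T,\,v_*+T)\big].$$
Both $T$ and $B_T$ have exponential moments bounded uniformly in $v$ and $y$. Differentiating at $h=0$ bounds each $\partial_y^k\Psi$ by a polynomial in $|y|$.

*Derivatives in $v$.* Let $f_{m,k}=\partial_v^m\partial_y^k\Psi$. Differentiating $\mathcal A\Psi=0$ gives
$$(v^2-y)f_{m+1,k}-\tau f_{m+2,k}=f_{m,k+1}+kf_{m+1,k-1}-2mvf_{m,k}-m(m-1)f_{m-1,k}. \tag{12}$$
We argue by induction on $m$, and for fixed $m$ on $k$. By the induction hypothesis, the right side is at most $Mv$ in absolute value on $[v_*,\infty)$, with $M$ polynomial in $|y|$. If $|f_{m+1,k}|$ exceeded $M$ at some point there, (12) would make it increase from that point on. This would contradict the boundedness of $f_{m,k}$. So every $f_{m,k}$ is bounded by a polynomial in $|y|$ on $\{v\ge1\}$.

*Derivatives in $u$.* In (12), write $vf_{m,k}=u\cdot v^2f_{m,k}$. Induction on $m$ then shows that $\partial_uf_{m,k}=-v^2f_{m+1,k}$ is a finite combination of the $f_{i,l}$ with coefficients polynomial in $(y,u)$. The set of such combinations is therefore stable under $\partial_u$ and $\partial_y$. This proves the lemma. □

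### A.2. *Proof of Lemma 6*

*The identities (9).* For $f=f(y,v)$ and $g=g(y)$, the equation $\mathcal A\Psi=0$ gives
$$\begin{aligned}\mathcal A(f\Psi_v)&=\big(f_y+\tau f_{vv}-(y-v^2)f_v+2vf\big)\Psi_v-2f_v\Psi_y,\\ \mathcal A(g\Psi_y)&=g'\Psi_y-g\Psi_v,\\ \mathcal A(v\Psi_y+\tau\Psi_{yy})&=(y-v^2)\Psi_y-v\Psi_v .\end{aligned}$$
Hence
$$\mathcal A\mathcal H\Psi=5(v^4+2v)\Psi_v-5(v^2+y)\Psi_y,\qquad\mathcal A(y\mathcal E\Psi)=4y\Psi_y-(v+3yv^2)\Psi_v. \tag{13}$$
The first formula in (13) is the second identity in (9).

A direct calculation gives the operator identities
$$\mathcal A\mathcal D=(\mathcal D+v)\mathcal A-\mathcal B,\qquad[\mathcal D,\mathcal B]+v\mathcal B=\tfrac14(5v^2+y)\partial_y-\tfrac14(5v^4+3yv^2+3v)\partial_v .$$
The first of these yields $\mathcal A\Psi_1=-\mathcal B\Psi$, and then
$$\mathcal A\mathcal D^2\Psi=-2\mathcal B\Psi_1-([\mathcal D,\mathcal B]+v\mathcal B)\Psi .$$
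Combining this with (13) gives the third identity in (9).

*Regularity.* The operators $\mathcal A$, $\mathcal D$, $\mathcal E$ have polynomial coefficients in both coordinate systems, so they preserve regularity. Also
$$v^3\Psi_v-v\Psi_y=v(y\Psi_v+\tau\Psi_{vv})=O(u).$$
So all the $\Psi_i$ are regular.

For regular $f$ we have $\mathcal Bf=v\mathcal Af-yvf_v+O(u^2)$. Thus $v\mathcal B\Psi=-y\Psi_y+O(u)$, while $\mathcal E\Psi=y\Psi_y+O(u)$. By (9), $\mathcal A\Psi_2=O(u)$. Similarly $\mathcal B\Psi_1=-v\mathcal B\Psi+O(u)$, so $\mathcal A\Psi_3=O(u)$. Hence $v\mathcal A\Psi_i$ and $\mathcal B\Psi_i$ are regular for $i=2,3$.

*The expansions (10).* In the variables $(\bar y,u)$, put $\mathcal P=\partial_u-\partial_{\bar y}$. Then $\partial_v=-u^2\mathcal P$, and $\mathcal A\Psi=0$ becomes
$$\partial_u\Psi=(\bar y+u)u^2\mathcal P\Psi-\tau(u^4\mathcal P^2+2u^3\mathcal P)\Psi,\qquad\Psi|_{u=0}=F .$$
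Iterating gives $\mathcal P\Psi=-F'-u^2\bar yF'+O(u^3)$ and $\mathcal P^2\Psi=F''+O(u)$. So
$$\partial_u\Psi=-u^2\bar yF'+(2\tau-1)u^3F'-u^4(\bar y^2F'+\tau F'')+O(u^5),$$
which is the first line of (10).

Next,
$$\mathcal D=-\tfrac14(1+\bar yu^2+u^3)\mathcal P+(\gamma-\tfrac14)\partial_{\bar y}.$$
Applying it once gives the second line, and applying it again gives $\mathcal D^2\Psi=\gamma^2F''+O(u)$. Finally, $\mathcal H\Psi=5A_2+O(u)$ and $y\mathcal E\Psi=\bar y^2F'+O(u)$. These give the third line. □

## APPENDIX B: PROOF OF PROPOSITION 3

Suppose that some normalization of $l_1$ converges to $F$. We pass to subsequences freely. After an arbitrarily small perturbation, we may assume that $\pi_1<\pi_2$ and that $\hat\sigma(\pi_p-\hat c)\to\infty$.

### B.1. *Bounded $n$*

We may take $n$ constant. In law, $XX^*=\sum_j\lambda_jg_jg_j^*$, with independent standard Gaussian vectors $g_j$ of length $n$. Assume that $\lambda_j/\|\lambda\|_2\to\alpha_j$ for each $j$. By the central limit theorem,
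$$\frac{XX^*-(\operatorname{tr}\Sigma)\,\mathrm{Id}}{\|\lambda\|_2}\Longrightarrow\sum_j\alpha_j(g_jg_j^*-\mathrm{Id})+\Big(1-\sum_j\alpha_j^2\Big)^{1/2}W,$$
where $W$ is an independent $n\times n$ GOE or GUE matrix.

If $\alpha_1>0$, the top eigenvalue of the limit dominates its $(1,1)$ entry, whose upper tail is at least exponential. If $\alpha_1=0$, the top eigenvalue is nondegenerate and has a sub-Gaussian upper tail. By (8), neither law is an affine image of $F$. This contradicts the convergence of types theorem.

### B.2. *A sharper upper tail bound*

**LEMMA 7.** *If $N\ge64$, $v\ge0$ and $y\ge\max(y_0,8)$, then $1-Q\le e^{-\theta I_*/2}$, where*
$$I_*=\int_{z_0}^c(x-K_0(z))\,dz\ge\tfrac12(x-\mu)(c-z_0).$$

PROOF. The inequality for $I_*$ follows from convexity. By (7), the corresponding integral $I_*(t)$ at time $t$ increases with $t$.

Since $|\xi_0|\le1/4$, we have $v^2r_0\le8$ at $v=-2$. So $\sigma(c-z_t)\ge2$ and $I_*(t)\ge y$. At $v=-1/2$ it follows that $I\ge I_*(t)-y/2\ge I_*(t)/2$.

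Let $q$ be the supremum of $1-Q$ over states that satisfy the hypotheses and whose integral is at least the given $I_*$. To reach $\pi_0$, the process must first reach $v=-1/2$. By Lemma 4 this has probability at most $1/2$. From there, by Lemma 5, it meets $z_t$ before $c$ with probability at most $e^{-\theta I_*/2}$. If it returns to $c$ first, it is again in the class defining $q$. Hence $q\le\frac12(e^{-\theta I_*/2}+q)$. □

### B.3. *The case $n\to\infty$*

Scale so that $\hat\sigma=1$. Then $\hat\xi_0\to0$, and we may assume that $\hat\xi_j\to\xi_j^*$ for each $j\ge1$. Since $\inf\hat\kappa>0$, we have $\xi_1^*>0$. Also
$$\hat\nu\Rightarrow\omega\delta_0+\sum_j\xi_j^{*3}\delta_{\xi_j^*},\qquad\omega=1-\sum_j\xi_j^{*3}\ge0 .$$
By Helly's theorem, we may assume that $P(l_1\le\hat\mu+s)\to G(s)$ for every $s$.

*Step 1: $G(s)\to1$ as $s\to\infty$, and if $\omega=0$ then $s^{-3/2}\log(1-G(s))\to-\infty$.*

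Add the population eigenvalue $1/\hat c$. This increases $l_1$, and it gives a state with $K_0=\hat K$, $v=0$ and $y=s$. Lemma 4 proves the first claim.

If $\omega=0$, then
$$\hat K(\hat c-\ell)-\hat\mu\to\ell^2\sum_j\frac{\xi_j^{*3}}{1+\xi_j^*\ell},$$
and the limit is $o(\ell^2)$ as $\ell\to\infty$. So for any $R$ and all large $s$, eventually $c-z_0\ge R\sqrt s$. Lemma 7 proves the second claim.

In the remaining steps we delete all $\lambda_j$ with $j\ge2$ and $\hat\xi_j>1/M$, for some $M>1/\xi_1^*$. This decreases $l_1$, so upper bounds on the new $Q$ are upper bounds on $G$. The new state has $w=\pi_1$ and
$$K_0(\hat c+z)=\hat\mu-a_M-b_Mz+z^2\int_{\xi\le1/M}\frac{\hat\nu(d\xi)}{1-\xi z}. \tag{14}$$
Here $a_M=\sum\hat\xi_j$ and $b_M=\sum\hat\xi_j^2$, the sums running over all $j\ge1$ with $\hat\xi_j>1/M$. Note that $a_M\le M^2$ and $\hat\xi_1^2\le b_M\le M$.

*Step 2: $G(s)<1$ for every $s$.*

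Take $M=4/\xi_1^*$ and a large fixed $R$, and let $\mathcal I=[\hat c-R,\hat c+M/2]$. Far enough along the sequence, $\hat c\ge2R$ and $w(0)\le\hat c+M/3$. While $w\in\mathcal I$, we have on $\mathcal I$
$$|\partial_tK_t(z)|\le\sum_J\frac{|\epsilon_j|}{(\pi_j-z)^2|\pi_j-w|}\le8 .$$
By (14), the drift of $w$ for $t\le1$ is then bounded above, uniformly along the sequence. So, with probability bounded away from $0$, $w$ leaves $\mathcal I$ through its left endpoint before time $1$.

At that time, raise $x$ to $x'=\max(x,K_t(\hat c))+1$. If $R$ is large enough, (14) gives $K_t\ge x'+1$ on $[\hat c-R,\hat c-R/2]$. Lemma 5 then gives $Q_t\le e^{-\theta R/2}$. The claim follows because $Q_t$ is a martingale.

By Steps 1 and 2, $G$ takes two distinct values in $(0,1)$. Our assumption therefore forces
$$G(s)=F(as+b)\qquad\text{for some }a\in(0,\infty),\ b\in\mathbb R .$$
If $\omega=0$, Step 1 contradicts (8). Assume from now on that $\omega>0$.

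Fix a small $\varepsilon>0$, and take $M=\sqrt s/\varepsilon$ and $x=\hat\mu\pm s$. We take limits first along the sequence and then as $s\to\infty$. Since $\sum\xi_j^{*3}<\infty$, we have $a_M=o(M^2)$ and $b_M=o(M)$. By (14), the new state satisfies
$$c=\hat c+o(\sqrt s),\qquad\mu=\hat\mu+o(s),\qquad\sigma^3\to\omega .$$
Hence
$$y=\pm S\ \text{ with }S\sim\omega^{-1/3}s,\qquad v=o(\sqrt S),\qquad\delta^2S\le C\varepsilon^2,$$
where $\delta=\max_j|\xi_j(0)|$ and $C$ now depends on $\omega$. In particular, Lemma 2 applies.

*Step 3: $a^3\ge1/\omega$.*

Start from $y=-S$, and stop when $y=-1$ or at time $\zeta$. Let $U=\exp(\theta(y^3/12-yv/2))$. From (5) and $r_0-1=vr_1$,
$$\frac{\mathcal GU}{\theta U}=\frac{y^2vr_1}4-\frac{vr_0}2+\frac{yv^2r_0}2+\frac{yr_1}2+\frac{\eta y^3}4 .$$
The last term is nonpositive, and $|r_1|\le2\delta r_0$. Maximizing over $v$, we bound the right side by $Cr_0(\delta^2S^3+\delta S+1)$. By Lemma 2, its time integral is at most $C\varepsilon^2S^3+o(S^3)$.

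When $y=-1$ we have $Q\le CU$. This is clear for $v\ge-3$. For $v\le-3$, we have $v^2r_0\ge v^2/(1+|v|)>2$, so Lemma 5 at the level $y=1$ gives $Q\le e^{-\theta(|v|-3)}$.

Optional stopping now yields
$$G(-s)\le\exp\big(-(\theta/12-C\varepsilon^2-o(1))\,s^3/\omega\big).$$
Comparing with (8) and letting $\varepsilon\to0$ gives $a^3\ge1/\omega$.

*Step 4: $a^3\le0.81/\omega$.*

Start from $y=S$, and consider the event
$$\sqrt{2\tau}\,\tilde B_{\tilde t}\le-2S\tilde t+0.01\sqrt S\qquad\text{for all }\tilde t\le1.2/\sqrt S .$$
By the Cameron–Martin formula, its probability is at least $\exp(-(1.2+o(1))\theta S^{3/2})$.

For small $\varepsilon$, as long as $|v|\le2\sqrt S$ and $y\le1.01S$, we have $0.97\le r_0\le2$ and $\dot y\le3$, and the drift of $v$ is at most $1.02S$. On the event above, $v$ therefore reaches $-1.1\sqrt S$ while $y\le1.01S$.

At that moment, $K_t-x\ge0.05\,\sigma S$ at points with normalized coordinate in $[-1.1\sqrt S,-1.05\sqrt S]$. So $Q_t\le1/2$ by Lemma 5. Hence
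$$1-G(s)\ge\exp\big(-(1.2+o(1))\,\theta\,\omega^{-1/2}s^{3/2}\big).$$
By (8), $\frac43a^{3/2}\le1.2\,\omega^{-1/2}$, which is the claim.

Steps 3 and 4 contradict each other. This proves Proposition 3. □
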